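# The approximability of hereditary discrepancy, and the limits of vector colorings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The hereditary discrepancy of polynomially many sets on $n$ points can be approximated within $O(\log^{3/2}n)$ in polynomial time. The best previous hardness result ruled out only factors below $2$. We show that the exponent $3/2$ is optimal, unless 3SAT on $m$ clauses has a randomized algorithm running in time $2^{m^{1-\Omega(1)}}$. We also construct, unconditionally, set systems whose discrepancy is $\Omega(\log n)$ times their hereditary vector discrepancy. This disproves a conjecture of Matoušek and shows that Bansal's rounding theorem is tight.

## 1. Introduction

Let $\mathcal F$ be a family of $m$ subsets of $[n]$, and write $x(F)=\sum_{j\in F}x_j$. Define
$$\operatorname{disc}\mathcal F=\min_{x\in\{\pm1\}^n}\max_{F\in\mathcal F}|x(F)|.$$
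The *vector discrepancy* is defined in the same way, with unit vectors in place of signs. The hereditary versions, $\operatorname{herdisc}$ and $\operatorname{hervecdisc}$, are the maxima over all restrictions to subsets of $[n]$.

Nikolov [N] proved the Komlós conjecture for vector colorings and proposed semidefinite programming as a route to sharper efficient discrepancy bounds. The Komlós conjecture has since been proved by Guo, Fang and Lu [GFL]. We address two general questions behind this program: how closely can an efficient computation determine hereditary discrepancy, and how closely do vector colorings determine it?

### Previous results

Discrepancy itself is essentially inapproximable [CNN]. For hereditary discrepancy, Nikolov, Talwar and Zhang [NTZ] gave the first polylogarithmic approximation. The best known ratio is $O(\log^{3/2}m)$, achieved by the $\gamma_2$ norm (Nikolov–Talwar [NT]; Matoušek–Nikolov–Talwar [MNT]). The best previous lower bound is NP-hardness for factors below $2$, due to Austrin, Guruswami and Håstad [AGH].

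For vector colorings, Bansal [B] proved
$$\operatorname{herdisc}\mathcal F=O(\log mn)\cdot\operatorname{hervecdisc}\mathcal F.\tag{1}$$
Matoušek [Mat] conjectured that $\log mn$ can be replaced by $\sqrt{\log mn}$, and the route proposed in [N] rests on this conjecture. Gaps of order $\sqrt{\log n}$ were known. Li and Nikolov [LN] record the tightness of (1) as open.

### New results

**Theorem 1.** Fix $\varepsilon\in(0,1/2)$. There is a randomized reduction that maps a 3CNF formula with $m_0$ clauses, in time $\exp(O(m_0^{1-\varepsilon/3}))$, to a number $D>0$ and a system $\mathcal F$ of at most $n^2$ sets on $n$ points. With probability $1-o(1)$:

* if the formula is unsatisfiable, then $\operatorname{herdisc}\mathcal F\le D$;
* if it is satisfiable, then $\operatorname{herdisc}\mathcal F\ge D(\log n)^{3/2-\varepsilon}$.

**Corollary 2.** Assume that for every $\beta>0$, 3SAT on $m_0$ clauses has no bounded-error randomized algorithm running in time $\exp(O(m_0^{1-\beta}))$. Then for every $\varepsilon>0$, no randomized polynomial-time algorithm approximates the hereditary discrepancy of systems of at most $n^2$ sets on $n$ points within a factor $(\log n)^{3/2-\varepsilon}$.

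The exponent matches that of [NT, MNT]. We do not assume the Exponential Time Hypothesis, only this weak randomized form of it; see [MIT] for hypotheses of this kind. We do not prove NP-hardness.

The hereditary vector discrepancy and the determinant lower bound each determine $\operatorname{herdisc}$ within $O(\log n)$ on these instances, by (1) and [LSV, JR]. Under the same hypothesis, neither can therefore be approximated within $(\log n)^{1/2-\varepsilon}$.

**Theorem 3.** For infinitely many $n$ there is a system of at most $n^4$ sets on $n$ points with
$$\operatorname{disc}\mathcal F=\Omega(\log^{3/2}n),\qquad \operatorname{hervecdisc}\mathcal F=O(\log^{1/2}n).$$
Thus Matoušek's conjecture is false and (1) is tight.

### Outline

The reduction builds $T\approx(\log n)^{1-O(\varepsilon)}$ random $0/1$ matrices on the same columns, called *layers*. Each has about $2\Delta$ ones per column, and their numbers of rows grow geometrically. A set of $\mathcal F$ is essentially a union of rows from different layers.

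If the formula is satisfiable, one set of columns concentrates on few rows in every layer. Each layer then has discrepancy $\Omega(\sqrt{T\Delta})$, and the unions have discrepancy $\Omega(T^{3/2}\sqrt\Delta)$.

If the formula is unsatisfiable, consider any set $S$ of columns. Layers with far more than $|S|$ rows are sparse on $S$. Layers with far fewer rows can be balanced well below $\sqrt\Delta$. At most one layer remains. Iterating partial colorings to the end would cost $\sqrt\Delta$ in each layer, so we need a criterion that gives a full coloring in one step (Lemma 5).

Lemma 5 builds on the Fourier approach to discrepancy in [HR, FS]. Section 4 adapts entropy and birthday-repetition arguments for Densest $k$-Subgraph [BKRW, Man], together with the blowing-up method [AGK]. Lemma 8 uses dissociated sets and Riesz products, as in Chang's lemma [Ch]. Amplification by taking all sub-unions appears in [LN], and parity on ternary trees appears in [NNN].

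## 2. Tools

Logarithms are natural unless indicated, and $|\cdot|$ denotes the Euclidean norm of a vector. We use the Berry–Esseen theorem and the following standard results.

**Chernoff.** A sum of independent variables in $[0,\tau]$ with mean at most $\mu$ exceeds $u\ge6\mu$ with probability at most $2^{-u/\tau}$.

**Partial coloring** ([G], with Šidák's inequality). Put $\Psi(\lambda)=-\log\Pr(|g|\le\lambda)$ for a standard Gaussian $g$. There are constants $c_0,C_0>0$ such that the following holds. If $a_i\in\mathbb R^s$ and $b_i>0$ satisfy $\sum_i\Psi(b_i/|a_i|)\le c_0s$, then some $x\in\{0,\pm1\}^s$ has at least $c_0s$ nonzero entries and satisfies $|\langle a_i,x\rangle|\le C_0b_i$ for all $i$.

Here $\Psi(\lambda)$ is always $O(\lambda^{-2})$. It is $O(\log(2/\lambda))$ for $\lambda\le1$ and $O(e^{-\lambda^2/2})$ for $\lambda\ge1$.

**Dual Sudakov** [LT, §3.3]. Let $\operatorname{cov}(A)$ be the logarithm of the least number of $\ell_\infty$-balls of radius $1/40$ that cover $A$. If $B$ has $s$ columns, each of norm at most $\nu$, then
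$$\operatorname{cov}\{B^\top\omega:|\omega|\le r\}=O(r^2\nu^2\log 2s).\tag{2}$$

**Concentration on permutations** [Mau]. If a function $f$ of a uniform permutation of $[k]$ changes by at most $2$ under any transposition, then $\Pr(f\le\mathbb Ef-u)\le 2e^{-\Omega(u^2/k)}$.

**Prékopa–Leindler.** If nonnegative measurable functions satisfy $h(\frac{x+y}2)\ge\sqrt{f(x)g(y)}$ for all $x,y$, then $\int h\ge\sqrt{\int f\int g}$.

**Subgaussian signings** [BDGL]. For vectors $b_j$ of norm at most $1$, there are random signs $\epsilon_j$ with $\mathbb E\langle h,\sum_j\epsilon_jb_j\rangle^2=O(|h|^2)$ for all $h$.

We also need an elementary decomposition.

**Lemma 4.** Suppose that for every $s$, every $s\times s$ submatrix of $A$ has at most $as$ nonzero entries. Then the entries can be partitioned to give $A=U+V$, where $U$ has at most $a$ nonzeros per row and $V$ has at most $a$ nonzeros per column.

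*Proof.* Every nonempty submatrix has a row or column with at most $a$ nonzeros. Indeed, if it has at least as many rows as columns, keep all its columns and equally many rows, and average over these rows. The other case is symmetric. Assign such a row to $U$, or such a column to $V$, delete it, and repeat. ∎

## 3. A criterion for full colorings

Let $B$ be a real matrix with columns $b_1,\dots,b_s$. Define
$$\mathcal E(\omega)=|\omega|^2+\operatorname{dist}(B^\top\omega,\pi\mathbb Z^s)^2,\qquad \mathcal P_q=\{B^\top\omega:\mathcal E(\omega)\le q\}.$$

**Lemma 5.** Suppose that for every integer $q\ge1$, the set $\mathcal P_q$ can be covered by at most $e^{q/100}$ sets of $\ell_\infty$-diameter at most $1/4$. Then there is a random $x\in\{\pm1\}^s$ such that
$$\mathbb E\,e^{\langle h,Bx\rangle}\le3e^{|h|^2/2}\quad\text{for all }h.$$

*Proof.* For uniform signs $x$ and a standard Gaussian vector $\omega$,
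$$\mathcal Z(h):=\mathbb E_x e^{-|Bx-h|^2/2}=\mathbb E_\omega\Big[\cos\langle h,\omega\rangle\prod_j\cos\langle b_j,\omega\rangle\Big].\tag{3}$$
Let $\phi(y)=\cos y$ for $|y|\le\pi/2$, and $\phi(y)=0$ otherwise. For $k\in\mathbb Z^s$ put
$$\Phi_k(\omega)=e^{-|\omega|^2/2}\prod_j\phi(\langle b_j,\omega\rangle-\pi k_j),\qquad I_k=\int\Phi_k,\qquad \mu_k=\max\Phi_k.$$
Then $\sum_k\Phi_k(\omega)=e^{-|\omega|^2/2}\prod_j|\cos\langle b_j,\omega\rangle|$. We show that the term $k=0$ dominates.

*Step 1: $I_k\le\mu_kI_0$.* We have $\phi(a+b)\phi(a-b)\le\phi(a)^2\phi(b)^2$. Indeed, if the left side is nonzero, then $|a|+|b|<\pi/2$ and it equals $\cos^2a\cos^2b-\sin^2a\sin^2b$. With the parallelogram identity, this gives
$$\sqrt{\Phi_k(\omega)\Phi_k(-\omega')}\le\Phi_k\Big(\frac{\omega-\omega'}2\Big)\Phi_0\Big(\frac{\omega+\omega'}2\Big)\le\mu_k\Phi_0\Big(\frac{\omega+\omega'}2\Big).$$
Now apply Prékopa–Leindler.

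*Step 2: $\sum_{k\ne0}\mu_k\le1/2$.* For each $k\neq0$ with $\mu_k>0$, choose a maximizer $\omega_k$. Put $u_k=B^\top\omega_k$ and $q_k=\lceil\mathcal E(\omega_k)\rceil$. Then $\|u_k-\pi k\|_\infty<\pi/2$. Since $\phi(y)\le e^{-y^2/2}$, we have $\mu_k\le e^{-(q_k-1)/2}$.

The set $\mathcal P_{69}$ contains $0$ and has diameter at most $1/4$, because $e^{0.69}<2$. Hence $q_k\ge70$.

Group the indices $k$ by the value $q=q_k$ and by a covering set of $\mathcal P_q$ containing $u_k$. Fix a group, and let $J$ be the set of coordinates on which its members do not all agree. Each such coordinate takes two values, so the group has at most $2^{|J|}$ members.

For $j\in J$, the numbers $(u_k)_j$ lie in an interval of length $1/4$ containing a zero of the cosine. So every member has $\mu_k\le4^{-|J|}$. The geometric mean of our two bounds gives $\mu_k\le2^{-|J|}e^{-(q-1)/4}$. Therefore
$$\sum_{k\ne0}\mu_k\le\sum_{q\ge70}e^{q/100-(q-1)/4}<\tfrac12.$$

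*Step 3.* Up to the Gaussian normalizing constant, (3) now gives $\mathcal Z(0)\ge I_0/2$ and $\mathcal Z(h)\le3I_0/2$. Choose $x$ with probability proportional to $e^{-|Bx|^2/2}$. Then $\mathbb Ee^{\langle h,Bx\rangle}=e^{|h|^2/2}\mathcal Z(h)/\mathcal Z(0)\le 3e^{|h|^2/2}$. ∎

## 4. Unsatisfiability implies expansion

Dinur's PCP theorem [D] maps a 3CNF formula with $m_0$ clauses, in polynomial time, to one with $N\le m_0(\log m_0)^{O(1)}$ clauses. Satisfiable formulas stay satisfiable. Otherwise at most $(1-\delta)N$ clauses can be satisfied simultaneously, where $\delta>0$ is absolute. By repeating all clauses, we may assume $N\ge m_0$.

Form the usual graph on literal occurrences, joining two occurrences if they share a clause or contradict each other. Its vertex set $\Sigma$ has size at most $3N$, and:

* **Yes case** (satisfiable): there is an independent set of size $N$.
* **No case** (unsatisfiable): every independent set has size at most $(1-\delta)N$.

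Put $\alpha=\varepsilon/2<1/4$ and
$$\ell=\lceil N^{1-\alpha}\rceil,\quad L=\lceil3\ell\log_2N\rceil,\quad \eta=L^{-100},\quad \Gamma=\frac{\ell^2}{N\log N},\quad T=\Big\lfloor\frac{\Gamma}{300\log L}\Big\rfloor,$$
$$P=2^L,\qquad M=P^{20},\qquad\Delta=P^{18}.$$
Thus $L=N^{1-\alpha+o(1)}$, while $\Gamma$ and $T$ are $N^{1-2\alpha+o(1)}$. In particular $T=o(L)$. Throughout, $N$ is large and "whp" means with probability $1-o(1)$.

Let $\mathcal X\subseteq\Sigma^{2\ell}$ consist of the tuples with no two entries adjacent in the graph. Repetitions are allowed. The ground set is
$$\Omega=\mathcal X\times[M],\qquad n=|\Omega|.$$
For $j=(X,i)\in\Omega$ and $y\in\Sigma^\ell$, let $\kappa(y|j)$ be the probability that a uniformly random rearrangement of $X$ begins with $y$.

**Lemma 6.** In the No case, let $S\subseteq\Omega$ have size $s\le MN^{2\ell}e^\Gamma$. Put $w(y)=\sum_{j\in S}\kappa(y|j)$ and $R=\{y:w(y)>MN^\ell e^{-\Gamma}\}$. Then $\sum_{y\in R}w(y)\le2\eta s$.

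*Proof.* Write $H$ for entropy and put $\gamma=\delta/10$. We first show that every distribution $\mu$ on $\Sigma$ satisfies
$$H(\mu)\ge\log N-2\gamma\quad\Longrightarrow\quad(\mu\otimes\mu)(\text{adjacent pairs})=\Omega(1/N).\tag{4}$$
Let $W=\{a:\mu(a)\ge\beta/N\}$ for a small constant $\beta$. The mass outside $W$ is at most $3\beta$. If $|W|\le(1-\delta/2)N$, then
$$H(\mu)\le\log\big((1-\delta/2)N\big)+O(\beta\log(1/\beta))\le\log N-\delta/4,$$
contrary to assumption. So $|W|>(1-\delta/2)N$. A maximal matching in $W$ leaves an independent set uncovered, so it has at least $\delta N/4$ edges. Each edge has probability at least $\beta^2/N^2$, which proves (4).

Let $S'=\{j\in S:\kappa(R|j)\ge\eta\}$. It suffices to show $|S'|\le\eta s$. Suppose otherwise. Choose $j\in S'$ uniformly and rearrange its tuple uniformly, obtaining $Y=(Y_1,\dots,Y_{2\ell})$. This sequence is exchangeable, and
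$$H(Y)\ge\log(\eta s/M).$$

Let $Y'$ be the first half of $Y$, and let $f$ be its Hamming distance from $R$. Conditional on any $j\in S'$, we have $\Pr(f=0)\ge\eta$. Concentration on permutations gives $\mathbb Ef=O(\sqrt{\ell\log(1/\eta)})$. We can describe $Y'$ by a nearest point of $R$ and a list of changes. Since $|R|\le se^\Gamma/(MN^\ell)$,
$$H(Y')\le\log|R|+\log(\ell+1)+\mathbb Ef\cdot\log(3N\ell)\le\log(s/M)-\ell\log N+2\Gamma.$$
Here the error terms are $N^{(1-\alpha)/2+o(1)}=o(\Gamma)$. It follows that
$$H(Y')\le\ell\log N+3\Gamma,\qquad H(Y)-H(Y')\ge\ell\log N-3\Gamma.\tag{5}$$

Put $h_i=H(Y_i|Y_{<i})$. By exchangeability,
$$h_i-h_{i+1}=I(Y_i;Y_{i+1}|Y_{<i})\ge0.$$
So (5) gives $h_i\ge h_{\ell+1}\ge\log N-3\Gamma/\ell\ge\log N-\gamma$ for $i\le\ell$.

Fix $i\le\ell$. Given $Y_{<i}$, the variables $Y_i$ and $Y_{i+1}$ have the same law $\mu$. They are never adjacent, so their mutual information is at least
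$$-\log\big(1-(\mu\otimes\mu)(\text{adjacent pairs})\big).$$
We always have $H(\mu)\le\log 3N$, and $\mathbb EH(\mu)\ge\log N-\gamma$. Hence the hypothesis of (4) holds with probability at least $\gamma/2$, and $h_i-h_{i+1}=\Omega(1/N)$. Summing,
$$H(Y')\ge\ell h_{\ell+1}+\Omega(\ell^2/N)\ge\ell\log N-3\Gamma+\Omega(\Gamma\log N).$$
This contradicts (5). ∎

## 5. The set system

Put $b=\lceil MN^\ell/T\rceil$. A *base row* is a pair $v=(y,i)\in\Sigma^\ell\times[b]$. Define $p(v,j)=\kappa(y|j)/b$, so that $\sum_vp(v,j)=1$.

For $t\in[T]$, let
$$D_t=MN^{2\ell}\eta^{-3t}\le MN^{2\ell}e^\Gamma.$$
The number of base rows, $\sum_tD_t$, and $n$ are all at most $MP$. Also $n\ge M$, so $\log n=\Theta(L)$.

Choose independent uniformly random maps $\sigma_t$ from the base rows to $[D_t]$, and set
$$p_t(r,j)=\frac1{D_t}+\sum_{v:\sigma_t(v)=r}p(v,j).$$
The sum has mean $1/D_t$ and independent terms bounded by $1/b$. Since $b/M\ge N^\ell/T$, Chernoff's bound gives, whp,
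$$p_t(r,j)\le1/M\quad\text{for all }t,r,j.\tag{6}$$
The reduction aborts if (6) fails.

Layer $A_t$ is a $D_t\times n$ matrix with $0/1$ entries. Given the maps, all entries in all layers are independent, with
$$\Pr(A_t(r,j)=1)=\Delta p_t(r,j).$$
These probabilities are at most $P^{-2}$. Chernoff's bound shows that the following hold whp.

* **(a)** In each layer, columns have at most $12\Delta$ ones and rows have at most $6\Delta P$ ones.
* **(b)** In each layer, two distinct columns share at most $\Delta/P$ ones.
* **(c)** Two rows from different layers share at most $6\Delta/P$ ones.

Indeed, the four means are at most $2\Delta$, $\Delta P$, $2\Delta/P^2$ and $\Delta/P$.

For each base row $v$, define
$$E_{v,t}=\{j:A_t(\sigma_t(v),j)=1\},\qquad E'_{v,t}=E_{v,t}\setminus\bigcup_{u<t}E_{v,u}.$$
The output is
$$\mathcal F=\Big\{\bigcup_{t\in J}E'_{v,t}\ :\ v\text{ a base row},\ J\subseteq[T]\Big\}.$$
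These unions are disjoint unions. There are at most $MP2^T\le n^2$ sets, and the construction takes time $e^{O(L)}$. The rational probabilities can be sampled within this time with negligible total error.

## 6. The Yes case

We prove that whp
$$\operatorname{herdisc}\mathcal F=\Omega(T^{3/2}\sqrt\Delta).\tag{7}$$

Let $I$ be an independent set of size $N$. Put $S^*=I^{2\ell}\times[M]$ and $R^*=I^\ell\times[b]$. For $v\in R^*$,
$$\sum_{j\in S^*}p(v,j)=\frac{MN^\ell}b=\frac{|S^*|}{|R^*|}\in[T/2,T].$$
A given $v\in R^*$ collides with another member of $R^*$ under some $\sigma_t$ with probability at most $\sum_t|R^*|/D_t\le2\eta^3$. So whp the set $R^\circ$ of members with no collision has size at least $|R^*|/2$. Fix maps with this property and (6). The $Q=T|R^\circ|\ge|S^*|/2$ sets $E_{v,t}$ with $v\in R^\circ$ are then independent.

Fix a coloring $x$ of $S^*$, extended by zero. Reveal these sets one at a time, in increasing order of $t$. Suppose that the sets $E_{v,u}$ with $u<t$ satisfy the size bound in (a). Then, conditional on the past, $x(E'_{v,t})$ is a sum of independent variables bounded by $1$, with variance at least
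$$\tfrac12\big(\Delta T/2-6T\Delta P\cdot P^{-2}\big)\ge\Delta T/8.$$
By Berry–Esseen, there is a constant $c>0$ such that $|x(E'_{v,t})|\le c\sqrt{\Delta T}$ has conditional probability at most $2^{-12}$.

Call $(v,t)$ *small* if this inequality and the preceding size bounds hold. The probability that at least half the pairs are small is at most $2^Q2^{-6Q}$. There are at most $2^{2Q}$ colorings, so whp every coloring has fewer than $Q/2$ small pairs.

Given (a), every coloring therefore has a base row $v$ with $|x(E'_{v,t})|>c\sqrt{\Delta T}$ for at least $T/2$ values of $t$. At least $T/4$ of these sums have the same sign. Their union proves (7).

## 7. The No case

We prove that whp
$$\operatorname{herdisc}\mathcal F=O(\sqrt\Delta\log L).\tag{8}$$

Write $\bar A_t=A_t/\sqrt\Delta$. Let $K$ be the matrix whose rows are the indicators of the sets $E_{v,t}\setminus E'_{v,t}$, divided by $\sqrt\Delta$. Define
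$$\|x\|_*=\sum_t\|\bar A_tx\|_\infty+T\|Kx\|_\infty.$$
Then $|x(F)|\le\sqrt\Delta\,\|x\|_*$ for all $F\in\mathcal F$. It suffices to color every $S\subseteq\Omega$ with $\|x\|_*=O(\log L)$.

For a set $S$ of size $s$, call layer $t$ *coarse* if $D_t\le\eta s$, *fine* if $s\le\eta D_t$, and *middle* otherwise. Since $D_{t+1}/D_t=\eta^{-3}$, there is at most one middle layer.

### 7.1 Fine layers

**Lemma 7.** Whp, for all $t$ and all $s\le\eta D_t$, every $s\times s$ submatrix of $A_t$ has at most $54\eta\Delta s$ ones.

*Proof.* Fix sets $R$ of rows and $S$ of columns, both of size $s$. We bound $\sum_{r\in R,j\in S}p_t(r,j)$.

The terms $1/D_t$ contribute at most $\eta s$. By Lemma 6, base rows $(y,i)$ with $w(y)>MN^\ell e^{-\Gamma}$ contribute at most $2\eta s$.

Every other base row has total weight at most $Te^{-\Gamma}$ on $S$, and is mapped into $R$ independently with probability at most $\eta$. These rows contribute more than $6\eta s$ with probability at most $2^{-6\eta se^\Gamma/T}$.

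Outside this event the sum is at most $9\eta s$. The submatrix then has more than $54\eta\Delta s$ ones with probability at most $2^{-54\eta\Delta s}$. Both failure probabilities are at most $e^{-L^2s}$, while there are $e^{O(Ls)}$ choices of $t,R,S$. ∎

Given $S$, apply Lemma 4 to each fine layer restricted to $S$, using a fixed deterministic rule. Stack the normalized results as $U+V$. By Lemma 7 and (c),
$$\text{the rows of }U,\text{ the rows of }K,\text{ and the columns of }V\text{ have norm at most }L^{-49}.\tag{9}$$
If the hypothesis of Lemma 4 fails for one of these restrictions, set $V=0$. This convention makes $V$ a function of $S$ and its fine layers alone.

Let $W\subseteq\mathbb R^S$ be spanned by the right singular vectors of $L^2V$ with singular value greater than $1$. Then
$$\dim W\le\|L^2V\|_F^2\le sL^{-94},\qquad \operatorname{dist}(L^2V^\top\zeta,W)\le|\zeta|\quad\text{for all }\zeta.\tag{10}$$

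### 7.2 Coarse layers

Suppose $S$ has a coarse layer. Let $C$ be the stack of the normalized coarse layers, restricted to $S$. Let $d$ be its number of rows and $c_j$ its columns. Then
$$M\le d\le\min(MP,2\eta s).$$
By (a) and (b), $|c_j|^2\le L$, and $|\langle c_i,c_j\rangle|\le L/P$ for $i\ne j$.

Put $\Lambda=2\pi\sqrt\Delta\,\mathbb Z^d$. Call $\psi\in\mathbb R^d$ *resonant* if $|\psi|\le L^{13}\sqrt d$ and some $w\in W$ with $|w|\le s$ satisfies
$$\sum_{j\in S}\cos(\langle c_j,\psi\rangle+w_j)\ge3s/4.$$

**Lemma 8.** Whp, for every such $S$ there are resonant vectors $\psi_1,\dots,\psi_g$, with $g\le L^2$, such that every resonant vector has the form
$$\psi=\sum_ia_i\psi_i+\lambda+\rho,\qquad a_i\in\{0,\pm1\},\quad\lambda\in\Lambda,\quad|\rho|\le L^2\sqrt d.$$

*Proof.* Call a sequence *separated* if each of its nontrivial $\{0,\pm1\}$-combinations has distance more than $L^2\sqrt d$ from $\Lambda$. A maximal separated sequence of resonant vectors gives the required representation. So it suffices to exclude such a sequence of length $g=L^2$.

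Fix $S$ and maps satisfying (6), and condition on the fine layers. This fixes $W$ and leaves the entries of $C$ independent.

Suppose a sequence exists, with witnesses $w_i$. Round the $\psi_i$ and $w_i$ to fixed $1/L$-nets of their respective balls. Given (a), the rounded vectors satisfy
$$\sum_{i=1}^g\sum_{j\in S}\cos\vartheta_{ij}\ge gs/2,\qquad \vartheta_{ij}:=\langle c_j,\psi_i\rangle+(w_i)_j.\tag{11}$$
Their nontrivial combinations still have distance at least $L^2\sqrt d/2$ from $\Lambda$. The number of possible rounded tuples is
$$\exp\big(O(L)\,g\,(d+\dim W)\big)\le e^s.$$

Fix a rounded tuple with this separation. A Bernoulli variable $X$ with mean $p\le1/2$ satisfies
$$|\mathbb Ee^{\mathrm iuX}|^2=1-2p(1-p)(1-\cos u)\le\exp\big(-\Omega(p\operatorname{dist}(u,2\pi\mathbb Z)^2)\big).$$
Every coarse entry has $p\ge\Delta/d$. So each nontrivial combination $\psi$ satisfies
$$|\mathbb Ee^{\mathrm i\langle c_j,\psi\rangle}|\le\exp\big(-\Omega(\operatorname{dist}(\psi,\Lambda)^2/d)\big)\le e^{-\Omega(L^4)}\le2^{-g}.$$

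For $|y|\le1$, convexity gives $e^{y/2}\le e^{1/8}(1+y\tanh\frac12)$. Expand $\prod_i(1+\tanh\frac12\cdot\cos\vartheta_{ij})$ into exponentials. The trivial combination contributes $1$, and the other coefficients have total absolute value at most $2^g$. Hence
$$\mathbb E\exp\Big(\tfrac12\sum_i\cos\vartheta_{ij}\Big)\le2e^{g/8}.$$
By independence of the columns and Markov's inequality, (11) has probability at most $(2e^{-g/8})^s$. Since $g=L^2$, this survives the union bound over rounded tuples, the $e^{O(Ls)}$ sets of size $s$, and all $s$. ∎

From now on, fix an outcome satisfying (a)–(c) and Lemmas 7 and 8.

### 7.3 Sets without a middle layer

**Lemma 9.** If $S$ has no middle layer, then it has a full coloring with $\|x\|_*=O(1)$.

*Proof.* Suppose first that there is a coarse layer. Let $Z$ be the span of the vectors in Lemma 8, and let $\Pi$ be the orthogonal projection onto $Z$. Call $j$ *exceptional* if $|\Pi c_j|>L^{-6}$.

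Any set $J$ of at most $L^{20}$ columns of $C$ has a Gram matrix of norm at most $L+L^{21}/P\le2L$. Thus
$$\sum_{j\in J}|\Pi c_j|^2\le2L\dim Z\le2L^3.$$
It follows that there are at most $2L^{15}$ exceptional columns. Color them $+1$. They contribute at most $2L^{15}/\sqrt\Delta\le1/L$ to any row of any $\bar A_t$ or of $K$.

Let $S'$ be the set of remaining columns. We apply Lemma 5 to the restriction to $S'$ of
$$B=\begin{pmatrix}L^2C\\L^2V\\L^{-1}\mathrm{Id}\end{pmatrix}.$$
Fix an integer $q\ge1$, and let $\omega=(\theta,\zeta,\xi)$ satisfy $\mathcal E(\omega)\le q$. On $S'$,
$$B^\top\omega=L^2C^\top\theta+(L^2V^\top\zeta+\xi/L).\tag{12}$$
We place $\mathcal P_q$ inside a sum of at most four sets, each with $\operatorname{cov}=o(q)$ uniformly in $q$. This verifies the hypothesis of Lemma 5.

By (2) and (9), the bracket in (12) ranges over a set with $\operatorname{cov}=O(q/L)$. It remains to treat $L^2C^\top\theta$.

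*Case $q\ge dL^2$.* We have $|\theta|\le\sqrt q$ and $\|L^2C^\top\theta\|_\infty\le L^3|\theta|$. A volumetric net gives
$$\operatorname{cov}\le d\log(1+80L^3\sqrt q)=O(q/L).$$

*Case $q<dL^2$.* Fix an even integer $k$ with
$$L^{10}\sqrt{d/q}\le k\le2L^{10}\sqrt{d/q}.$$
Let $w$ be the projection of $L^2V^\top\zeta\in\mathbb R^S$ onto $W$, so that $|w|\le\sqrt{sq}$. By (10) and (12), the restriction of $L^2C^\top\theta+w$ to $S'$ is within $3\sqrt q$ of $\pi\mathbb Z^{S'}$.

Put $\psi=kL^2\theta$. Since $k$ is even and $d\le2\eta s$,
$$\sum_{j\in S}\cos(\langle c_j,\psi\rangle+kw_j)\ge s-4L^{15}-\tfrac92k^2q\ge s-4L^{15}-18L^{20}d\ge3s/4.$$
Also $|\psi|\le2L^{12}\sqrt d$ and $|kw|\le2L^{10}\sqrt{ds}\le s$. So $\psi$ is resonant, and Lemma 8 gives
$$L^2\theta=z+\rho/k+\lambda/k,\qquad z\in Z,\quad|z|\le L^5\sqrt q,\quad|\rho/k|\le L^{-8}\sqrt q.$$
We cover the images of these three terms under $C^\top$.

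1. We have $C^\top z=(\Pi C)^\top z$, and the columns of $\Pi C$ in $S'$ have norm at most $L^{-6}$. So (2) gives $\operatorname{cov}=O(q/L)$.

2. For $C^\top\rho/k$, (2) gives the same bound, because $|c_j|\le\sqrt L$.

3. Write $\lambda=2\pi\sqrt\Delta\,y$ with $y\in\mathbb Z^d$. Since $|\lambda|\le2L^{15}\sqrt d$,
$$\|y\|_1\le|y|^2\le L^{30}d/\Delta\le P^4.$$
There are at most $(2d+1)^{P^4}$ such vectors. If $q>P^5$, this is $e^{o(q)}$. If $q\le P^5$, one ball suffices, because
$$\|C^\top\lambda/k\|_\infty\le2\pi P^4/k\le P^4\sqrt{q/M}<1/40.$$

So Lemma 5 applies. If there is no coarse layer, take $S'=S$ and omit $C$. Only the bracket in (12) occurs, and Lemma 5 again applies.

The resulting random coloring satisfies $\Pr(|\langle h,Bx\rangle|>L|h|)\le6e^{-L^2/2}$ for every $h$. By (9), every row of $C$, $U+V$ or $K$, restricted to $S'$, equals $B^\top h$ for some $h$ with $|h|\le2L^{-2}$. There are $e^{O(L)}$ such rows, so some coloring gives each of them a sum of absolute value at most $2/L$. Including the exceptional columns, $\|x\|_*\le6T/L=O(1)$. ∎

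### 7.4 Removing the middle layer

**Lemma 10.** Every $S$ has a partial coloring $x$ with at least $c_0|S|$ nonzero entries and $\|x\|_*=O(1)$.

*Proof.* Apply the partial coloring theorem. Use a large constant bound $C_1$ for the rows of the middle layer, and the bound $1/L$ for the rows of $C,V,U,K$. The contributions to $\sum\Psi$ are:

* $O(s/C_1^2)$ from the middle layer, whose squared Frobenius norm is at most $12s$;
* $O(dL)=o(s)$ from $C$;
* $O(L^2\|V\|_F^2)=o(s)$ from $V$;
* at most $e^{O(L)-L^{96}/2}=o(1)$ from $U$ and $K$, by (9).

For large $C_1$, the total is at most $c_0s$. ∎

Suppose $S$ has middle layer $t$, so that $\eta D_t<|S|<D_t/\eta$. Repeatedly apply Lemma 10 to half of the uncolored elements, rounding down. Each step colors a constant fraction, but at most half, of the remaining elements.

After $O(\log(1/\eta))=O(\log L)$ steps, the number of remaining elements first enters $(\eta D_t/2,\eta D_t]$. A set of this size has no middle layer, so Lemma 9 completes the coloring. The triangle inequality gives $\|x\|_*=O(\log L)$, which proves (8).

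**Proof of Theorem 1.** Take $D=\lceil\log^2L\rceil\sqrt\Delta$. In the No case, (8) gives $\operatorname{herdisc}\mathcal F\le D$. In the Yes case, (7) gives
$$\frac{\operatorname{herdisc}\mathcal F}{D}\ge(\log n)^{\frac32\cdot\frac{1-2\alpha}{1-\alpha}-o(1)}\ge(\log n)^{3/2-2\alpha},$$
since $\alpha<1/4$. Recall that $2\alpha=\varepsilon$. The running time is $e^{O(L)}$, where $L\le m_0^{1-\varepsilon/2+o(1)}$. ∎

For Corollary 2 we may assume $\varepsilon<1$. Applying Theorem 1 with $\varepsilon/2$, an approximation algorithm would distinguish the two cases and decide 3SAT in time $\exp(O(m_0^{1-\varepsilon/6}))$. ∎

## 8. Proof of Theorem 3

This section is independent of the reduction. The idea is that three unit vectors can sum to zero, while three signs cannot.

Let $T$ be a large integer. Take $T^2$ complete ternary trees of depth $T$. The ground set consists of their $n=T^23^T$ leaves. Identify each node with the set of leaves below it, which has odd size.

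Generate a random set as follows. Independently in each tree, choose a uniform depth in $[T]$, choose a uniform node at that depth, and keep the node with probability $1/2$. Take the union of the kept nodes. Let $\mathcal F$ consist of $m=n11^T\le n^4$ independent such sets.

### Signs

Fix a coloring $x$ and condition on the nodes chosen for one set $F$. Their sums $y_i$ are odd, so $|y_i|\ge1$. We have
$$x(F)=\tfrac12\sum_iy_i+\tfrac12\sum_i\epsilon_iy_i,$$
with independent uniform signs $\epsilon_i$.

Split the trees into $T$ batches of size $T$. In each batch, the sum $\sum\epsilon_iy_i$ has variance at least $T$ and fourth moment at most three times its squared variance. By Paley–Zygmund and symmetry, it has a prescribed sign and magnitude at least $\sqrt T/2$ with probability at least $3/32>1/11$.

Prescribe the sign of $\sum_iy_i$ in every batch, taking $+$ if this sum is zero. Then
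$$\Pr\big(|x(F)|\ge T^{3/2}/4\big)\ge11^{-T}.$$
All $m$ sets fail with probability at most $e^{-n}$. A union bound over the $2^n$ colorings gives $\operatorname{disc}\mathcal F\ge T^{3/2}/4$ with probability $1-o(1)$.

### Vectors

A *group* is a set of one, two or three leaves in one tree. A node *cuts* a singleton group if it contains it. It cuts a larger group if it contains some but not all of it. Give each node of depth $t\in[T]$ weight $3^{-t}$.

Call a family of disjoint groups *admissible* if each node cuts at most two groups and, in each tree, the nodes that cut a group have total weight at most $3$. Subfamilies of admissible families are admissible.

**Lemma 11.** Every set $S$ of leaves has an admissible partition.

*Proof.* Treat each tree separately. If it contains just one element of $S$, the cutting nodes have total weight at most $1/2$.

Otherwise, order its elements of $S$ from left to right. Each element $j$ marks the pair it forms with the neighbor whose lowest common ancestor with $j$ is deepest. Let that ancestor have depth $t_j-1$. The ancestor of $j$ at depth $t_j$ contains no other element of $S$. These nodes are disjoint, so $\sum_j3^{-t_j}\le1$.

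The nodes containing exactly one member of the pair marked by $j$ have total weight at most $2\sum_{t\ge t_j}3^{-t}=3\cdot3^{-t_j}$.

The marked pairs link the elements into runs of length at least two. Split each run into consecutive groups of size two or three. A node that cuts a group separates a marked pair, so the cutting nodes have total weight at most $3$. Each node is an interval of leaves, so it cuts at most two groups. ∎

Fix $s$ of the random sets and an admissible family of $s$ groups. In any one tree, a chosen node cuts some group with probability at most $3/T$. So the number of pairs (set, tree) for which this happens is a sum of independent indicators with mean at most $3Ts$.

There are at most $m^sn^{3s}=2^{O(Ts)}$ choices of the sets and groups. By Chernoff's bound, with probability $1-o(1)$ this number is $O(Ts)$ for all $s$ and all choices. Fix an outcome with this property and with the discrepancy lower bound.

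Given $S$, take an admissible partition. Label the elements $j$ of each group $g$ by the distinct $|g|$-th roots of unity $\omega_j$. Define the complex matrix
$$A_{F,g}=\sum_{j\in F\cap g}\omega_j.$$
Its entries have modulus at most $1$. An entry is nonzero only if the node chosen by $F$ in the relevant tree cuts $g$. Hence every $s\times s$ submatrix has $O(Ts)$ nonzero entries. By Lemma 4, $A=U+V$, where the rows of $U$ and the columns of $V$ have squared norm at most some $a=O(T)$.

Apply the subgaussian signing theorem to the vectors $(e_g,Ve_g/\sqrt a)/\sqrt2$, separating real and imaginary parts. It gives random signs $\epsilon_g$ such that, for every $F$,
$$\mathbb E|(U\epsilon)_F|^2=O(a),\qquad\mathbb E|(V\epsilon)_F|^2=O(a).$$
Assign to $j\in g$ the complex random variable $u_j=\omega_j\epsilon_g$. These are unit vectors in a real Hilbert space, and they span at most $|S|$ dimensions. For every $F$,
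$$\Big\|\sum_{j\in F\cap S}u_j\Big\|^2=\mathbb E|(A\epsilon)_F|^2=O(T).$$
Thus $\operatorname{hervecdisc}\mathcal F=O(\sqrt T)$. Since $T=\Theta(\log n)$, Theorem 3 follows. ∎

## References

[AGH] P. Austrin, V. Guruswami, J. Håstad. $(2+\varepsilon)$-Sat is NP-hard. *SIAM J. Comput.* 46 (2017).

[AGK] R. Ahlswede, P. Gács, J. Körner. Bounds on conditional probabilities with applications in multi-user communication. *Z. Wahrsch. Verw. Gebiete* 34 (1976).

[B] N. Bansal. Constructive algorithms for discrepancy minimization. FOCS 2010.

[BDGL] N. Bansal, D. Dadush, S. Garg, S. Lovett. The Gram–Schmidt walk: a cure for the Banaszczyk blues. *Theory of Computing* 15 (2019).

[BKRW] M. Braverman, Y. K. Ko, A. Rubinstein, O. Weinstein. ETH hardness for densest-$k$-subgraph with perfect completeness. SODA 2017.

[Ch] M.-C. Chang. A polynomial bound in Freiman's theorem. *Duke Math. J.* 113 (2002).

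[CNN] M. Charikar, A. Newman, A. Nikolov. Tight hardness results for minimizing discrepancy. SODA 2011.

[D] I. Dinur. The PCP theorem by gap amplification. *J. ACM* 54 (2007).

[FS] C. Franks, M. Saks. On the discrepancy of random matrices with many columns. arXiv:1807.04318.

[G] A. Giannopoulos. On some vector balancing problems. *Studia Math.* 122 (1997).

[GFL] S. Guo, E. X. Fang, J. Lu. Vector balancing via directional total variation. arXiv:2609.11189.

[HR] R. Hoberg, T. Rothvoss. A Fourier-analytic approach for the discrepancy of random set systems. arXiv:1806.04484.

[JR] H. Jiang, V. Reis. A tighter relation between hereditary discrepancy and determinant lower bound. SOSA 2022.

[LN] L. Li, A. Nikolov. On the gap between hereditary discrepancy and the determinant lower bound. arXiv:2303.08167.

[LSV] L. Lovász, J. Spencer, K. Vesztergombi. Discrepancy of set-systems and matrices. *European J. Combin.* 7 (1986).

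[LT] M. Ledoux, M. Talagrand. *Probability in Banach Spaces.* Springer, 1991.

[Man] P. Manurangsi. Almost-polynomial ratio ETH-hardness of approximating densest $k$-subgraph. STOC 2017.

[Mat] J. Matoušek. The determinant bound for discrepancy is almost tight. *Proc. Amer. Math. Soc.* 141 (2013).

[Mau] B. Maurey. Construction de suites symétriques. *C. R. Acad. Sci. Paris* 288 (1979).

[MIT] MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, J. Lynch. ETH is dead, long live SH. arXiv:2611.02650.

[MNT] J. Matoušek, A. Nikolov, K. Talwar. Factorization norms and hereditary discrepancy. *Int. Math. Res. Not.* (2020).

[N] A. Nikolov. The Komlós conjecture holds for vector colorings. arXiv, January 2013.

[NNN] A. Newman, O. Neiman, A. Nikolov. Beck's three permutations conjecture: a counterexample and some consequences. FOCS 2012.

[NT] A. Nikolov, K. Talwar. Approximating hereditary discrepancy via small width ellipsoids. SODA 2015.

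[NTZ] A. Nikolov, K. Talwar, L. Zhang. The geometry of differential privacy: the sparse and approximate cases. STOC 2013.
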